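\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\kk}{\mathbf k}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\Ot}{\widetilde O}
\newcommand{\out}{\mathrm{out}}
\newcommand{\inn}{\mathrm{in}}

\title{Periodic points for rational self-maps twisted by Frobenius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a separable dominant rational self-map of a $k$-dimensional projective variety over $\mathbb F_q$, and $F$ the Frobenius map. For $m\neq0$ we count the periodic points with $f^n(x)=F^m(x)$ in a Zariski open set. Their number is the largest of $k+1$ monomials in $q$ and the dynamical degrees of $f$, up to an error which is uniform in $(n,m)$ and saves a power of the gap to the next monomial. Nothing is assumed about the dynamical degrees. In particular, the algebraic entropy is always an exact growth rate of periodic points. We also count the ordinary periodic points, with an exponentially small relative error, for all cohomologically hyperbolic maps with zero differential.
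\end{abstract}

\maketitle

\section{Introduction}

A basic task in algebraic dynamics is to read the number of periodic points from the dynamical degrees. The algebraic entropy always bounds the growth rate of isolated periodic points from above \cite{DNT17,DZ,Li}. Exact asymptotics have been obtained when one degree dominates, for instance for maps with a dominant topological degree \cite{DNT15,DZ} and for birational maps of surfaces \cite{Li}. For the Zariski density of periodic points under such a hypothesis, see \cite{Fak,Xie}.

Dinh and Zhong \cite{DZ} raise two questions. What happens when the topological degree does not dominate? And can the relative error be made exponentially small \cite[Problem 1.7]{DZ}? The upper bound is not attained in general: the map $(x,y)\mapsto(x^2,y+1)$ of the affine plane has positive algebraic entropy and no isolated periodic point. We show that over a finite field both questions have an answer for arbitrary dynamical degrees, once the period equation is twisted by a power of Frobenius. This power may be very small compared with the period.

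Let $f\colon X\dashrightarrow X$ be a dominant rational map of a geometrically integral projective variety of dimension $k\ge1$ over $\mathbb F_q$. Let $d_0,\dots,d_k$ be its dynamical degrees and $h_a(f)=\max_p\log d_p$ its algebraic entropy. The Frobenius map $F$ commutes with $f$ and is bijective on $X(\overline{\mathbb F}_q)$. We call a dense open subset $U$ of the smooth locus \emph{admissible} if it is defined over the ground field, $f$ is regular on $U$, and $f$ is \'etale on $U$ in case $f$ is separable. For $n\geq1$ and $m\in\mathbb Z$ put
\[
P_{n,m}(U)=\{x\in X(\overline{\mathbb F}_q)\ :\ x,f(x),\dots,f^n(x)\in U,\ \ f^n(x)=F^m(x)\}.
\]
These points are $f$-periodic with orbit in $U$, since $F^l(x)=x$ implies $f^{nl}(x)=x$. For $0\le p\le k$ set
\[
T_p=d_p^{\,n}\,q^{m(k-p)}\ \text{ if }m>0,\qquad T_p=d_p^{\,n}\,q^{|m|p}\ \text{ if }m<0.
\]
Let $T\ge T'$ be the two largest terms of the list $T_0,\dots,T_k$, and let $\delta=T'/T$.

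Our first main theorem counts these points, without multiplicities.

\begin{theorem}\label{t:main1}
Let $f$ be as above and $U$ an admissible open set. There is a constant $C$ such that
\[
\bigl|\#P_{n,m}(U)-T\bigr|\le C\,n^C\,\delta^{1/4}\,T
\]
for all $n\ge1$ and all $m<0$. If $f$ is separable, the same holds for all $m>0$.
\end{theorem}

\begin{remark}[Twisted Lang--Weil estimates]
For fixed $n$ and $m\to+\infty$ we have $T=q^{mk}$. This case is contained in Hrushovski's theorem \cite{Hru,SV}, which covers arbitrary correspondences and has the better relative error $O(q^{-m/2})$. That theorem, like Fujiwara's trace formula \cite{Fuj}, needs $q^m$ to be large in terms of the correspondence, here the graph of $f^n$. Theorem \ref{t:main1} also covers the range where the degree of $f^n$ is far larger than $q^m$, in which the dynamical degrees take over the main term. Its proof uses no \'etale cohomology. Counting functions for the joint action of a map and Frobenius were considered by Kontsevich \cite{Kon}.
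\end{remark}

Taking $m$ small gives equality in the entropy bound, even when several dynamical degrees are maximal.

\begin{corollary}\label{c:entropy}
Let $f$ be separable and $U$ admissible. Let $\lambda=\max_pd_p$, and let $p_-$ and $p_+$ be the smallest and the largest index at which the maximum is attained. If $m=m(n)>0$ satisfies $m/\log n\to\infty$ and $m/n\to0$, then
\[
\#P_{n,m}(U)\sim\lambda^nq^{m(k-p_-)},\qquad \#P_{n,-m}(U)\sim\lambda^nq^{mp_+}.
\]
In particular, $\frac1n\log\#P_{n,\pm m}(U)\to h_a(f)$. Moreover, the numbers $\#P_{n,m}(U)$, $n\ge1$, $m\neq0$, determine all the dynamical degrees of $f$.
\end{corollary}

No twist is needed when the differential of $f$ vanishes. Recall that $f$ is \emph{cohomologically hyperbolic} if one of its dynamical degrees is strictly larger than all the others. Our second main theorem gives an error term of the kind asked for in \cite[Problem 1.7]{DZ}, whichever degree dominates.

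\begin{theorem}\label{t:main2}
Let $f$ be a cohomologically hyperbolic dominant rational self-map of a projective variety over an algebraically closed field of positive characteristic, with $df=0$. Let $\lambda>\lambda'$ be its two largest dynamical degrees and $U$ an admissible open set. Then, for every $\eta>\lambda^{3/4}\lambda'^{1/4}$, the number of fixed points of $f^n$ whose orbits lie in $U$ is $\lambda^n+O(\eta^n)$.
\end{theorem}

For any dominant rational map $g$ over $\mathbb F_q$, this applies to $F^r\circ g$ for all but at most $k$ integers $r\ge1$.

\begin{remark}[Necessity of the hypotheses]
Let $f(x)=x+x^q$ and let $n$ be a power of the characteristic. Then $f^n(x)=x+x^{q^n}$ has no fixed point in $\mathbb G_m$. So Theorem \ref{t:main1} does not extend to $m=0$, and the condition $df=0$ cannot be dropped from Theorem \ref{t:main2}.

The factor $n^C$ cannot be dropped either. Take $f(x,y)=(x,xy)$, $U=\{xy(y-1)\ne0\}$, $m$ prime and $n=q^m-1$. Then $T=q^{2m}$ and $\delta=q^{-m}$. The points of $P_{n,m}(U)$ lie in $(\mathbb F_{q^m}^*)^2$, and their coordinate $x$ does not generate $\mathbb F_{q^m}^*$. This excludes a proportion of points which is bounded below as $m\to\infty$.
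\end{remark}

\begin{remark}[Outline of the proofs]
We first show that $\#P_{n,m}(U)$ is exactly an intersection number on the space of orbits of length $n$. We then cut the orbit in the middle. A closed orbit becomes a pair of segments with two junctions, and the count becomes, up to a small error, a product $Z_1\cdot Z_2$ of two classes, one for each junction. By the Hodge index theorem, the pairing between such classes has rank one up to a small error. We may therefore replace one junction at a time by general linear conditions. This opens the closed orbit and leaves only degrees of iterates.

The rank-one estimate is a multilinear form of the argument by which Hu \cite{Hu} studies degree sequences, using the Ptolemy inequality of Hu and Jiang. We also use Hu's degree asymptotics. Counting points by the Hodge index theorem goes back to the proofs of the Riemann hypothesis for curves by Weil, Mattuck--Tate and Grothendieck.
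\end{remark}

We do not obtain a count of untwisted periodic points over $\mathbb C$. In particular, the following question is not settled here.

\begin{problem}
Is there an estimate $\lambda^n+O(\eta^n)$, with some $\eta<\lambda$, for all cohomologically hyperbolic maps in characteristic zero?
\end{problem}

\begin{remark}[The main obstacle]
The graph of $f^n$ may meet the graph of Frobenius outside $U\times U$ in components of large dimension and multiplicity. For fixed $n$ and large $m$, Frobenius contracts strongly enough to control them \cite{Fuj}. This is no longer so when $n$ is large. We do not estimate these components. We remove them by truncating an exceptional divisor, and a closing lemma (Proposition \ref{p:closing}) shows that the truncation retains exactly the points of $P_{n,m}(U)$. This step is where positive characteristic is needed.
\end{remark}

Section \ref{s:pre} collects the tools from intersection theory. The intersection formula is proved in Section \ref{s:formula} and the main results in Section \ref{s:proofs}. The following notation lets us treat both theorems together.

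\begin{notation}\label{n:main}
We work over an algebraically closed field $\kk$. After normalization we may assume that $X$ is normal. There are three cases:
\[
\begin{array}{llll}
\text{(A)}& m>0,\ f\text{ separable},&(F_0,F_1)=(F^m,\mathrm{id}),&(Q_0,Q_1)=(q^m,1);\\
\text{(B)}& m<0,&(F_0,F_1)=(\mathrm{id},F^{|m|}),&(Q_0,Q_1)=(1,q^{|m|});\\
\text{(C)}& m=0,\ df=0,&(F_0,F_1)=(\mathrm{id},\mathrm{id}),&(Q_0,Q_1)=(1,1).
\end{array}
\]
In (A) and (B), $\kk=\overline{\mathbb F}_q$. Put $Q=Q_0Q_1$. Let $P$ be the set of $x$ with $x,\dots,f^n(x)\in U$ and $F_0(x)=F_1(f^n(x))$. In all cases set $T_p=d_p^nQ_0^{k-p}Q_1^p$ and define $T$ and $\delta$ as above.

Let $\fb$ be the ideal sheaf of $X\setminus U$. Fix a very ample divisor $H$, defined over $\mathbb F_q$ in (A) and (B), such that $\fb\otimes\mathcal O(H)$ is globally generated. We write $u=\Ot(w)$ if $|u|\le Cn^Cw$ with $C$ depending only on $X,f,U,H$.
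\end{notation}

\section{Preliminary}\label{s:pre}

For divisor classes, $D\le D'$ means that $D'-D$ is pseudo-effective. Such an inequality is preserved by intersection with nef classes.

\begin{definition}[Orbit spaces and dynamical degrees]
For $l\geq0$ let $O_l^\circ$ be the set of $(x_0,\dots,x_l)\in U^{l+1}$ with $x_{j+1}=f(x_j)$, and $O_l$ its closure in $X^{l+1}$. Let $H_j$ and $\fb_j$ be the pullbacks of $H$ and $\fb$ by $x_j$. Then $O_l^\circ$ is smooth and irreducible of dimension $k$, and its complement in $O_l$ is the zero set of $\fb_0\cdots\fb_l$. Put
\[
\deg_p(f^l)=H_0^{k-p}\cdot H_l^p,\qquad d_p=\lim_{l\to\infty}\deg_p(f^l)^{1/l},\qquad \mu_i=d_i/d_{i-1}.
\]
The limits exist, and $\mu_1\ge\dots\ge\mu_k>0$; see \cite{Dang,DS,Tru}. For $p=0$ and $p=k$ we have $\deg_p(f^l)=d_p^l\,H^k$.
\end{definition}

\begin{theorem}[{\cite[Theorems 1.1 and 1.5]{Hu}}]\label{t:hu}
In any characteristic the following hold.
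\begin{enumerate}
\item There is $C$ with $\deg_p(f^l)\le C(l+1)^Cd_p^l$ for all $p$ and $l$.
\item If $0<p<k$ and $(\mu_{p+1}/\mu_p)^{1/2}<\theta<1$, then $\deg_p(f^l)=C_pd_p^l(1+O(\theta^l))$ for some constant $C_p>0$.
\end{enumerate}
\end{theorem}

The next bound on mixed degrees is of a known type (cf.~\cite{DS,Xie}).

\begin{lemma}\label{l:mixed}
If $n\ge l\ge j_1\ge\dots\ge j_k\ge0$, then $H_{j_1}\cdots H_{j_k}=\Ot(\mu_1^{j_1}\cdots\mu_k^{j_k})$ on $O_l$.
\end{lemma}

\begin{proof}
We use the reverse Khovanskii--Teissier inequality \cite{Dang,JL}: if $N$ is nef and big and $\alpha,\beta$ are products of $i$ and $k-i$ nef classes, then
\[
(N^k)(\alpha\cdot\beta)\le c_k(\alpha\cdot N^{k-i})(N^i\cdot\beta),
\]
where $c_k$ depends only on $k$. Put $u_i=H_{j_i}^iH_{j_{i+1}}\cdots H_{j_k}$. Taking $N=H_{j_{i+1}}$ and $\alpha=H_{j_i}^i$ gives
\[
(H^k)\,u_i\le c_k\deg_i(f^{j_i-j_{i+1}})\,u_{i+1}.
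\]
Since $u_k=d_k^{j_k}H^k$, the bound on $u_1$ follows from Theorem \ref{t:hu}(1).
\end{proof}

\begin{lemma}[Rank one]\label{l:rankone}
Let $A,B$ be nef classes on an irreducible projective variety of dimension $2k$, and $e_i=A^i\cdot B^{2k-i}$. Let $\alpha,\alpha'$ be products of $k$ nef classes $\le A$, and $\beta,\beta'$ products of $k$ nef classes $\le B$. Then
\[
|(\alpha\cdot\beta)(\alpha'\cdot\beta')-(\alpha\cdot\beta')(\alpha'\cdot\beta)|\le C\,e_k\sqrt{e_{k-1}e_{k+1}},
\]
where $C$ depends only on $k$.
\end{lemma}

\begin{proof}
Write each factor $A_i$ as $(A_i+A)-A$, and likewise for $B$. By multilinearity we may assume that the factors of $\alpha,\alpha'$ lie between $A$ and $2A$, and those of $\beta,\beta'$ between $B$ and $2B$. Every number of the form $\alpha\cdot\beta$ then lies in $[e_k,4^ke_k]$, and we may assume $e_k>0$. Put
\[
R(\alpha,\alpha';\beta,\beta')=\log\frac{(\alpha\cdot\beta)(\alpha'\cdot\beta')}{(\alpha\cdot\beta')(\alpha'\cdot\beta)}.
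\]
It suffices to show $R=O(\sqrt{e_{k-1}e_{k+1}}/e_k)$. If we change one factor at a time, $R$ becomes a sum of $k^2$ terms of the same form. So we may assume that $\alpha,\alpha'$ differ only in one factor $A_1,A_1'$, and $\beta,\beta'$ only in one factor $B_1,B_1'$.

Let $\langle\cdot,\cdot\rangle$ be the bilinear form given by intersection with the $2k-2$ common factors. By the Hodge index theorem it has at most one positive eigenvalue. It therefore satisfies the Ptolemy inequality \cite[Proposition 2.2 and Lemma 2.3]{Hu}
\[
\Bigl|\sqrt{\langle A_1,B_1\rangle\langle A_1',B_1'\rangle}-\sqrt{\langle A_1,B_1'\rangle\langle A_1',B_1\rangle}\Bigr|
\le\sqrt{\langle A_1,A_1'\rangle\langle B_1,B_1'\rangle}.
\]
The right side is at most $4^k\sqrt{e_{k+1}e_{k-1}}$, and both roots on the left are at least $e_k$. The bound on $R$ follows.
\end{proof}

\begin{definition}[Arcs]
Let $K=\kk((z))$. An \emph{arc} of a projective scheme is a $K$-point $x$. It extends to $\operatorname{Spec}\kk[[z]]$, and the image of the closed point is its \emph{center}. We write $v_x(\fa)\in\mathbb N\cup\{\infty\}$ for the order of an ideal sheaf $\fa$ along $x$. For arcs $x,y$ of one variety, $v(x,y)$ is the order of the ideal of the diagonal along $(x,y)$. For $x\in U(K)$ put $b(x)=v_x(\fb)$. For $x\in O_l^\circ(K)$ put $b(x)=\sum_jb(x_j)$.
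\end{definition}

Note that $v(Fx,Fy)=q\,v(x,y)$. An arc $x\in O_l^\circ(K)$ has its center in $O_l^\circ$ if and only if $b(x)=0$.

\begin{definition}[Truncated divisors]
For a nonzero ideal sheaf $\fa$ on a projective variety, $E(\fa)$ is the effective Cartier divisor which it defines on any normal model dominating its blowup. Intersection numbers are computed on a sufficiently high model. We set
\[
(E(\fa)-E(\fa'))_+=E(\fa)-E(\fa+\fa').
\]
This divisor is effective, and its order along an arc is $\max(0,v_x(\fa)-v_x(\fa'))$.
\end{definition}

Comparing orders, we get for divisors $E,E',E''$ of the form $E(\fa)$ that
\begin{equation}\label{e:lip}
0\le(E-E')_+-(E-E'-E'')_+\le E''.
\end{equation}
If $L,L',\fa\otimes L,\fa'\otimes L'$ are globally generated, then
\begin{equation}\label{e:diff}
(E(\fa)-E(\fa'))_+=\bigl(L+L'-E(\fa+\fa')\bigr)-\bigl(L+L'-E(\fa)\bigr)
\end{equation}
is a difference of two globally generated classes, each $\le L+L'$.

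\begin{lemma}[Localization]\label{l:local}
Let $\Sigma$ be a projective scheme of pure dimension $k$, and $\Sigma^\circ$ a dense Cohen--Macaulay open subset. Let $J$ be an ideal with $J\otimes L$ globally generated. Assume that on $\Sigma^\circ$ it is locally generated by $k$ elements and defines a finite scheme $S$. Let $\fa$ be an ideal which is trivial on $\Sigma^\circ$, and $\rho\ge1$ an integer. Assume that every $x\in\Sigma^\circ(K)$ with $\rho\,v_x(J)>v_x(\fa)$ has its center in $\Sigma^\circ$. Then
\[
(L-E(J))^{k-1}\cdot(\rho E(J)-E(\fa))_+\cdot[\Sigma]=\rho\,\operatorname{length}(S).
\]
\end{lemma}

\begin{proof}
Work on a model of each component of $\Sigma$. Every point in the support of $D=(\rho E(J)-E(\fa))_+$ is the center of an arc in $\Sigma^\circ\setminus S$, and $D$ has positive order along this arc. By assumption the support of $D$ therefore lies over $\Sigma^\circ$. There $D=\rho E(J)$, which lies over $S$. The contribution of $s\in S$ is $\rho$ times the Samuel multiplicity of $J$ at $s$. This multiplicity is the length of $S$ at $s$, because $J$ is a parameter ideal in a Cohen--Macaulay ring \cite[\S4.3 and \S7.1]{Ful}.
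\end{proof}

\section{A closing lemma and an intersection formula}\label{s:formula}

In this section we express $\#P$ as an intersection number on $O_n$. We begin by moving orbit segments of arcs. The loss of precision is linear in their order of contact with $X\setminus U$.

\begin{lemma}[Shadowing]\label{l:shadow}
There is an integer $c\ge1$, independent of $l$, with the following property. Let $x\in O_l^\circ(K)$, $w\in X(K)$ and $r>c\,b(x)$.
\begin{enumerate}
\item If $v(x_0,w)\ge r$, there is $y\in O_l^\circ(K)$ with $y_0=w$ such that, for all $j$,
\[
b(y_j)=b(x_j),\qquad v(x_j,y_j)\ge r-c\,b(x).
\]
If moreover $df=0$ and $l\ge1$, then $v(x_l,y_l)\ge2r-c\,b(x)$.
\item If $f$ is separable and $v(x_l,w)\ge r$, there is $y\in O_l^\circ(K)$ with $y_l=w$ satisfying the two displayed conditions.
\end{enumerate}
\end{lemma}

\begin{proof}
For $x\in U(K)$, the inequality $v(x,y)>b(x)$ implies $b(y)=b(x)$. By induction on $l$, it is therefore enough to show that one forward or backward step at $x\in U(K)$ loses $O(b(x))$.

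We use two facts. First, if the zero set of $\fa$ is contained in that of $\fa'$, then $v_x(\fa)=O(v_x(\fa'))$. Second, let $\varphi$ be a rational map of projective varieties which is regular on an open set $V$, and let $b_V$ be the order of the ideal of the complement of $V$. Then, for some constant $c'$,
\begin{equation}\label{e:step}
v(x,y)>c'b_V(x)\quad\Longrightarrow\quad v(\varphi(x),\varphi(y))\ge v(x,y)-c'b_V(x).
\end{equation}
Indeed, $\varphi$ is represented by finitely many tuples of sections, and at each point of $V$ one tuple does not vanish. By the first fact, some tuple has order $\beta=O(b_V(x))$ along $x$. Dividing by a section of order $\beta$ loses at most $2\beta$.

Applying \eqref{e:step} to $f$ gives the forward step. If $df=0$, then $f$ factors on the smooth set $U$ through the relative Frobenius. The latter multiplies $v(\cdot,\cdot)$ by the characteristic, which gives the last claim of (1).

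For the backward step, cover $U$ by finitely many affine open sets on which $f$ is standard \'etale:
\[
V=\operatorname{Spec}\,(R[t]/(G))[1/g]\longrightarrow\operatorname{Spec}R\subset X,
\]
with $G'(t)$ invertible on $V$. For one of them, $b_V(x)=O(b(x))$. Then $t$, $1/g$, $1/G'(t)$ and fixed generators of $R$ have valuation at least $-O(b(x))$ at $x$. Suppose that $v(f(x),w)\ge r$, where $r$ exceeds a large multiple of $b(x)$. By \eqref{e:step}, the generators of $R$ at $w$ and at $f(x)$ agree to order $r-O(b(x))$. Evaluate the coefficients of $G$ at $w$. Hensel's lemma gives a root in $K$ which agrees with $t(x)$ to order $r-O(b(x))$. This defines $y\in V(K)$ with $f(y)=w$, whose affine coordinates agree with those of $x$ to order $r-O(b(x))$. Finally, apply \eqref{e:step} to the birational map from the projective closure of $V$ to $X$. We get $v(x,y)\ge r-O(b(x))$.
\end{proof}

On $O_n$, let $J_1$ be the pullback of the ideal of the diagonal by $(F_0x_0,F_1x_n)$, and put $L_1=Q_0H_0+Q_1H_n$. Then $J_1\otimes L_1$ is globally generated. In each of the three cases, one of the maps $F_0$ and $F_1\circ f^n$ is \'etale on $O_n^\circ$ and the other has zero differential. So $J_1$ defines a finite reduced subscheme of $O_n^\circ$, which we identify with $P$.

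\begin{proposition}[Closing lemma]\label{p:closing}
If $x\in O_n^\circ(K)$ satisfies $v_x(J_1)>2c\,b(x)$, then $b(x)=0$.
\end{proposition}

\begin{proof}
Let $r=v_x(J_1)$ and suppose first that $r$ is finite. In case (A), apply Lemma \ref{l:shadow}(2) with $w=F_0x_0$. The new segment $y$ satisfies
\[
v_y(J_1)=v(F_0y_0,F_0x_0)\ge Q\,(r-c\,b(x)).
\]
In cases (B) and (C), apply Lemma \ref{l:shadow}(1) with $w=F_1x_n$. Then $v_y(J_1)=v(F_1x_n,F_1y_n)$. This is at least $Q(r-c\,b(x))$ in (B) and at least $2r-c\,b(x)$ in (C).

In all cases $b(y_j)=b(x_j)$ for every $j$, and $v_y(J_1)\ge2(r-c\,b(x))>r$. We can thus repeat the construction. The orders of $J_1$ tend to infinity, so the segments form a Cauchy sequence. Its limit $x^*\in O_n^\circ(K)$ satisfies $b(x^*)=b(x)$ and $v_{x^*}(J_1)=\infty$. If $r=\infty$, take $x^*=x$.

Now $x^*$ is a $K$-point of the finite reduced $\kk$-scheme $P$. It is therefore constant, and $b(x^*)=0$.
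\end{proof}

Lemma \ref{l:local}, with $\fa=(\fb_0\cdots\fb_n)^{2c}$ and $\rho=1$, now gives the exact formula
\begin{equation}\label{e:exact}
\#P=(L_1-E(J_1))^{k-1}\cdot\Bigl(E(J_1)-2c\sum_{j=0}^nE(\fb_j)\Bigr)_+ .
\end{equation}

Next we show that the middle of the orbit has little effect on \eqref{e:exact}. Fix $p$ with $T_p=T$. Put
\[
\gamma_i=\mu_i(Q_1/Q_0)^{1/n},\qquad \omega_\tau=Q_0^{1-\tau/n}Q_1^{\tau/n}\ge1\quad(0\le\tau\le n).
\]
We have $\gamma_i^n=T_i/T_{i-1}$, and the $\gamma_i$ are non-increasing. Hence
\begin{equation}\label{e:gap}
\gamma_i^n\ge\delta^{-1}\ \ (i\le p),\qquad\gamma_i^n\le\delta\ \ (i>p),\qquad T=Q_0^k\prod_{i\le p}\gamma_i^n.
\end{equation}
Since $\omega_\tau\mu_i^\tau=Q_0\gamma_i^\tau$, Lemma \ref{l:mixed} gives
\begin{equation}\label{e:weighted}
\prod_{i=1}^k(\omega_{\tau_i}H_{j_i})=\Ot\Bigl(Q_0^k\prod_{i=1}^k\gamma_i^{\tau_i}\Bigr)
\quad\text{if } j_1\ge\dots\ge j_k\text{ and }|\tau_i-j_i|\le\tfrac12 .
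\end{equation}

\begin{proposition}\label{p:truncate}
We have $\#P=\Ot(T)$, and
\[
\#P=(L_1-E(J_1))^{k-1}\cdot\Bigl(E(J_1)-2c\sum_{j\notin(n/4,\,3n/4)}E(\fb_j)\Bigr)_++\Ot(\delta^{1/4}T).
\]
\end{proposition}

\begin{proof}
By \eqref{e:gap}, the product $Q_0^k\prod\gamma_i^{\tau_i}$ is maximal, and equal to $T$, when $\tau_i=n$ for $i\le p$ and $\tau_i=0$ for $i>p$. It is at most $\delta^{1/4}T$ if some $\tau_i$ lies in $[n/4,3n/4]$.

As $L_1=\omega_0H_0+\omega_nH_n$, we obtain $\#P\le L_1^k=\Ot(T)$. By \eqref{e:lip}, omitting the indices $j\in(n/4,3n/4)$ from \eqref{e:exact} changes the result by at most
\[
2c\sum_{n/4<j<3n/4}L_1^{k-1}\cdot\omega_jH_j=\Ot(\delta^{1/4}T).\qedhere
\]
\end{proof}

\section{Proofs of Theorems \ref{t:main1} and \ref{t:main2} and Corollary \ref{c:entropy}}\label{s:proofs}

In Subsection \ref{ss:cut} we cut the orbit into two segments and attach a class to each junction. In Subsection \ref{ss:glue} we show that each of these classes glues the segments together. The count is completed in Subsection \ref{ss:end}.

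\subsection{Cutting the orbit}\label{ss:cut}

Let $a=\lceil n/2\rceil$ and $W=O_a\times O_{n-a}$, with open subset $W^\circ=O_a^\circ\times O_{n-a}^\circ$. This is an irreducible variety of dimension $2k$. We write its points as
\[
(x_0,\dots,x_a;\ x_a',\dots,x_n'),
\]
and use primes for classes coming from the second segment. The coordinates $x_j$ with $j\le n/4$ and $x_j'$ with $j\ge3n/4$ are called \emph{outer}, and the others \emph{inner}. Let $\fb_{\out}$ and $\fb_{\inn}$ be the products of the pullbacks of $\fb$ by the outer and by the inner coordinates.

Let $J_1$ and $J_2$ be the pullbacks of the ideal of the diagonal by $(F_0x_0,F_1x_n')$ and by $(x_a,x_a')$. Put $L_1=Q_0H_0+Q_1H_n'$ and $L_2=H_a+H_a'$. Let $\Gamma_i^\circ\subset W^\circ$ be the subscheme defined by $J_i$, and $\Gamma_i$ its closure. Then $\Gamma_2=O_n$, and the notation $J_1,L_1$ agrees with that of Section \ref{s:formula}.

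\begin{lemma}\label{l:gamma}
The scheme $\Gamma_1^\circ$ is smooth and irreducible of dimension $k$, and
\[
\Gamma_1\cdot H_a^p\cdot H_a'^{\,k-p}=Q_0^{k-p}Q_1^p\deg_p(f^n).
\]
\end{lemma}

\begin{proof}
In cases (B) and (C), the coordinate $u=x_a'$ identifies $\Gamma_1^\circ$ with a dense open subset of $X$, and $x_a=F_1f^n(u)$. The formula follows.

In case (A), $\Gamma_1^\circ$ is \'etale of generic degree $d_k^{n-a}$ over the coordinate $x_0$. It is the image of a dense open subset of $X$ under $u\mapsto(x_0,x_a')=(f^{n-a}(u),F_0u)$. Since $u\mapsto x_0$ also has degree $d_k^{n-a}$, this parametrization is birational. The formula follows from $x_a=f^n(u)$ and $x_a'=F_0u$.
\end{proof}

Put $\rho=\lceil\sqrt Q\,\rceil$, so that $\rho\le Q$ and $\rho\le2\sqrt Q=2\omega_{n/2}$. Put $V=\rho^kT$. Consider the nef classes
\begin{align*}
A&=\sum_{j\le n/4}\omega_jH_j+\sum_{j\ge3n/4}\omega_jH_j',\\
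B&=\omega_{n/2}(H_a+H_a')+\sum_{n/4<j<a}\omega_jH_j+\sum_{a<j<3n/4}\omega_jH_j'.
\end{align*}

\begin{lemma}\label{l:volumes}
We have $A^k\cdot B^k=\Ot(V)$ and $A^{k\pm1}\cdot B^{k\mp1}=\Ot(\delta^{1/4}V)$.
\end{lemma}

\begin{proof}
Each summand of $A$ or $B$ has the form $\omega_\tau H_j$ with $\tau\le n/2$, or $\omega_\tau H_j'$ with $\tau\ge n/2$, where $|\tau-j|\le1/2$. We call $\tau$ its time.

Expand the intersection number into $O(n^{2k})$ monomials. A nonzero monomial has $k$ factors from each segment. Apply \eqref{e:weighted} to both segments, noting that the indices of the second are shifted by $a$. The monomial is then
\[
\Ot\Bigl(Q_0^{2k}\,d_k^{-n/2}\prod_{i=1}^k\gamma_i^{\sigma_i+\tau_i}\Bigr),
\]
where $\sigma_i\in[0,n/2]$ and $\tau_i\in[n/2,n]$ are the times of its factors in a suitable order. The expression in parentheses is maximal for
\[
(\sigma_i,\tau_i)=(n/2,n)\ \ (i\le p),\qquad(\sigma_i,\tau_i)=(0,n/2)\ \ (i>p).
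\]
Its value there is $Q^{k/2}T\le V$.

Exactly $k$ of these $2k$ optimal times equal $n/2$, and the other $k$ equal $0$ or $n$. The times in $A$ are at distance at least $n/4$ from $n/2$. The times in $B$ are at distance at least $n/4$ from $0$ and $n$. If $k+1$ factors come from $A$, or $k+1$ come from $B$, one of the times is thus at distance at least $n/4$ from its optimal value. By \eqref{e:gap}, we gain a factor $\delta^{1/4}$.
\end{proof}

We call the first segment \emph{movable} in case (A), and the second one movable in cases (B) and (C). Let $\fa_{\out}$ and $\fa_{\inn}$ be the products of the pullbacks of $\fb$ by the outer and by the inner coordinates of the movable segment. All summands of $A$ and $B$ from this segment have weight at least $\sqrt Q$. Hence
\begin{equation}\label{e:sizes}
\begin{aligned}
E(J_1)\le L_1&\le A,& E(\fb_{\out})&\le A,&\rho E(\fa_{\out})&\le2A,\\
\rho L_2&\le2B,& E(\fb_{\inn})&\le B,&\rho E(\fa_{\inn})&\le2B.
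\end{aligned}
\end{equation}
The last two inequalities in each row also hold for the corresponding sums of pullbacks of $H$. We define the \emph{junction classes}
\begin{align*}
Z_1&=(L_1-E(J_1))^{k-1}\cdot\bigl(E(J_1)-2cE(\fb_{\out})\bigr)_+,\\
Z_2&=(\rho L_2-\rho E(J_2))^{k-1}\cdot\bigl(\rho E(J_2)-2c\rho E(\fa_{\inn})\bigr)_+.
\end{align*}

Let $\widetilde W$ be the blowup of $W$ along $J_1$ and $J_1+\fb_{\out}^{2c}$. By \eqref{e:diff}, $Z_1$ is a difference of two products of $k$ globally generated classes on $\widetilde W$, each $\le(2c+1)A$. Likewise, $Z_2$ is a difference of two products of $k$ nef classes, each $\le(4c+2)B$. Proposition \ref{p:truncate} reads
\begin{equation}\label{e:P}
\#P=\Gamma_2\cdot Z_1+\Ot(\delta^{1/4}T).
\end{equation}
Here and below, $\Gamma_2$ also denotes its strict transform in $\widetilde W$.

\subsection{Gluing the segments}\label{ss:glue}

Put $\beta_0=\rho^kH_a^p\cdot H_a'^{\,k-p}$.

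\begin{proposition}\label{p:glue}
\leavevmode
\begin{enumerate}
\item If $\alpha$ is a product of $k$ globally generated classes on $\widetilde W$, each $\le(2c+1)A$, then
\[
\alpha\cdot Z_2=\rho^k\,\Gamma_2\cdot\alpha+\Ot(\delta^{1/4}V).
\]
\item We have $Z_1\cdot\beta_0=\Gamma_1\cdot\beta_0+\Ot(\delta^{1/4}V)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Put $\fa=(\fa_{\inn}\fa_{\out})^{2c\rho}J_1^{2c}$ and
\[
Z_2^*=(\rho L_2-\rho E(J_2))^{k-1}\cdot(\rho E(J_2)-E(\fa))_+.
\]
By \eqref{e:lip} and \eqref{e:sizes}, $\alpha\cdot(Z_2-Z_2^*)$ is bounded by a constant times $A^{k+1}\cdot B^{k-1}$. This is $\Ot(\delta^{1/4}V)$ by Lemma \ref{l:volumes}. It remains to prove that $\alpha\cdot Z_2^*=\rho^k\,\Gamma_2\cdot\alpha$.

Let $\Omega$ be the complement in $W^\circ$ of the zero set of $J_1$. We view it as a smooth open subset of $\widetilde W$. Let $\Sigma\subset\widetilde W$ be the intersection of general members of the $k$ linear systems in $\alpha$, and $\Sigma^\circ=\Sigma\cap\Omega$. Since the systems have no base points, a dimension count shows the following.
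\begin{itemize}
\item $\Sigma$ is empty or of pure dimension $k$, and $\Sigma^\circ$ is a dense local complete intersection open subset.
\item $\Sigma\cap\Gamma_2$ is finite and contained in $\Omega$. It is the subscheme of $\Sigma^\circ$ defined by $J_2$, and its length is $\Gamma_2\cdot\alpha$.
\end{itemize}
By Lemma \ref{l:local}, it suffices to show that an arc $x\in\Sigma^\circ(K)$ with $\rho\,v_x(J_2)>v_x(\fa)$ has its center on $\Gamma_2$.

Let $r=v_x(J_2)$, which we may assume finite. Let $s$ be the value of $b$ on the movable segment of $x$. The hypothesis gives
\[
r>2cs,\qquad \rho\,r>2v_x(J_1).
\]
Apply Lemma \ref{l:shadow} to the movable segment: part (2) with $w=x_a'$ in case (A), and part (1) with $w=x_a$ in cases (B) and (C). We obtain an arc $y\in\Gamma_2^\circ(K)$. Its coordinates in the movable segment agree with those of $x$ to order greater than $r/2$, and its other coordinates are unchanged. In particular, $x$ and $y$ have the same center in $W$.

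We compare the local generators of the two ideals blown up. The movable segment enters $J_1$ through $F_0x_0$ in case (A), and through $F_1x_n'$ otherwise. So the generators of $J_1$ along $x$ and $y$ agree to order greater than
\[
Qr/2\ge\rho r/2>v_x(J_1).
\]
Since $r/2>s$, the generators of each pullback of $\fb$ agree to an order greater than the order of that ideal along $x$. The same is then true for $\fb_{\out}^{2c}$, and hence for $J_1+\fb_{\out}^{2c}$.

Thus $x$ and $y$ have the same center in $\widetilde W$. This center lies on $\Gamma_2$, as required.

(2) Define $Z_1^*$ by replacing $\fb_{\out}$ with $\fb_{\out}\fb_{\inn}$ in $Z_1$. By \eqref{e:lip} and \eqref{e:sizes}, $(Z_1-Z_1^*)\cdot\beta_0$ is bounded by a constant times $A^{k-1}\cdot B^{k+1}=\Ot(\delta^{1/4}V)$.

Let $\Sigma\subset W$ be cut out by $p$ general members of $|H_a|$ and $k-p$ general members of $|H_a'|$, and put $\Sigma^\circ=\Sigma\cap W^\circ$. As before, $\Sigma\cap\Gamma_1$ is finite, is contained in $W^\circ$, and has length $\rho^{-k}\,\Gamma_1\cdot\beta_0$.

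Let $x\in\Sigma^\circ(K)$ satisfy $v_x(J_1)>2c\,v_x(\fb_{\out}\fb_{\inn})$. In case (A), apply Lemma \ref{l:shadow}(2) to the second segment with $w=F_0x_0$. In the other cases, apply Lemma \ref{l:shadow}(1) to the first segment with $w=F_1x_n'$. We get an arc of $\Gamma_1^\circ$ with the same center as $x$. This center lies in $\Sigma\cap\Gamma_1\subset\Sigma^\circ$. Lemma \ref{l:local} gives $Z_1^*\cdot\beta_0=\Gamma_1\cdot\beta_0$.
\end{proof}

\subsection{Proofs of the statements}\label{ss:end}

\begin{proof}[Proof of Theorems \ref{t:main1} and \ref{t:main2}]
We show that in all three cases of Notation \ref{n:main},
\begin{equation}\label{e:goal}
\#P=T+\Ot(\delta^{1/4}T).
\end{equation}
Cases (A) and (B) are Theorem \ref{t:main1}. In the setting of Theorem \ref{t:main2} we have $T=\lambda^n$ and $\delta=(\lambda'/\lambda)^n$, so that theorem follows from case (C).

If $\delta=1$, then \eqref{e:goal} is the first claim of Proposition \ref{p:truncate}. Assume $\delta<1$. Write
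\[
D(l)=\deg_p(f^l),\qquad M=Q_0^{k-p}Q_1^p,
\]
so that $T=Md_p^n$. If $0<p<k$, then \eqref{e:gap} gives $(\mu_{p+1}/\mu_p)^n\le\delta^2<1$. Apply Theorem \ref{t:hu}(2) with $\theta=(\mu_{p+1}/\mu_p)^{1/4}$, and note that $\theta^{n/2}\le\delta^{1/4}$. We find that $D(l)/d_p^l$ lies between two positive constants, and that
\begin{equation}\label{e:degrees}
\frac{D(n)^2}{D(a)D(n-a)}=d_p^n\bigl(1+O(\delta^{1/4})\bigr).
\end{equation}
Both assertions are trivial for $p=0$ and $p=k$.

Put $\alpha_0=(Q_0H_0)^{k-p}\cdot(Q_1H_n')^p$. Then $\Gamma_2\cdot\alpha_0=MD(n)$. Proposition \ref{p:glue}, Lemma \ref{l:gamma} and \eqref{e:P} yield
\begin{align*}
Z_1\cdot Z_2&=\rho^k\,\#P+\Ot(\delta^{1/4}V),\\
\alpha_0\cdot Z_2&=\rho^kMD(n)+\Ot(\delta^{1/4}V),\\
Z_1\cdot\beta_0&=\rho^kMD(n)+\Ot(\delta^{1/4}V).
\end{align*}
Since $W$ is a product, we also have
\[
\alpha_0\cdot\beta_0=\rho^kMD(a)D(n-a).
\]
The numbers $\rho^kMD(n)$ and $\alpha_0\cdot\beta_0$ are comparable to $V$.

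Apply Lemma \ref{l:rankone} on a model of $W$, with constant multiples of $A$ and $B$, to the products of nef classes which make up $Z_1,\alpha_0$ and $Z_2,\beta_0$. By Lemma \ref{l:volumes} we obtain
\[
(Z_1\cdot Z_2)(\alpha_0\cdot\beta_0)=(Z_1\cdot\beta_0)(\alpha_0\cdot Z_2)+\Ot(\delta^{1/4}V^2).
\]
Dividing by $\rho^k\,\alpha_0\cdot\beta_0$ gives
\[
\#P=M\,\frac{D(n)^2}{D(a)D(n-a)}+\Ot(\delta^{1/4}T).
\]
Together with \eqref{e:degrees}, this proves \eqref{e:goal}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:entropy}]
For the twist $m>0$ we have $T_i/T_{i-1}=\mu_i^nq^{-m}$. Here $\mu_i>1$ for $i\le p_-$ and $\mu_i\le1$ for $i>p_-$. Since $m/n\to0$, for large $n$ the maximum $T$ is attained at $p_-$ and $\delta\le q^{-m}$. Since $m/\log n\to\infty$, we have $n^Cq^{-m/4}\to0$. Theorem \ref{t:main1} gives the first asymptotic formula. The second follows in the same way from $T_i/T_{i-1}=\mu_i^nq^{m}$ for the twist $-m$.

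Finally, let $t$ be a nonzero real number with $q^t\notin\{\mu_1,\dots,\mu_k\}$, and take $m=\lfloor tn\rfloor$. Then $\delta$ decays exponentially in $n$, so
\[
\lim_{n\to\infty}\frac1n\log\#P_{n,m}(U)=k\max(t,0)\log q+\max_p\,(\log d_p-tp\log q).
\]
The sequence $(\log d_p)$ is concave. It is therefore recovered from this function of $t$ by Legendre duality.
\end{proof}

\end{document}
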